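\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\p}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fo}{\mathfrak o}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathsf H}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sph}{Sph}
\DeclareMathOperator{\Iw}{Iw}
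\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\title{A period formula for modular elliptic curves over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A modular elliptic curve with multiplicative reduction at a prime has two $p$-adic period lattices, one from Tate's uniformization and one from the cohomology of $p$-arithmetic groups. We prove that they are commensurable when the base field is CM. For imaginary quadratic fields this is a conjecture of Trifkovi\'c. We deduce the exceptional zero formula over CM fields.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime number $p$ and an imaginary CM field $F$ of degree $2r$, with maximal totally real subfield $F^+$. Fix a prime $\p\mid p$ of $F$, lying over the place $v$ of $F^+$. Let $E/F$ be an elliptic curve with multiplicative reduction at $\p$ and Tate period $q\in F_\p^\times$. We assume that $E$ is modular: some cuspidal representation $\pi$ of $\PGL_2(\A_F)$, cohomological for the trivial coefficient system, has the same local $L$-factors as $E$.

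\subsection{Automorphic periods}
Let $\Gamma$ be the intersection of $\SL_2(F)$ with a compact open subgroup of $\SL_2(\A_F^{\p,\infty})$. Let $\mathcal M$ be the group of $\Z$-valued measures of total mass zero on $\PP^1(F_\p)$. For $\Gamma$ small enough there is a non-torsion class $\phi\in H^r(\Gamma,\mathcal M)$ with the Hecke eigenvalues of $E$. Multiplicative integration turns $\phi$ into a class in $H^{r+1}(\Gamma,F_\p^\times)$. Its values on $H_{r+1}(\Gamma,\Z)$ form the \emph{period lattice} $\Lambda_\phi\subset F_\p^\times$. For each continuous homomorphism $\lambda:F_\p^\times\to\overline\Q_p$ there is an \emph{automorphic $\LL$-invariant} $\LL_\lambda(\pi)$, and $\lambda=\LL_\lambda(\pi)\ord$ on $\Lambda_\phi$.

Stark--Heegner points are constructed on the torus $\overline F_\p^\times/\Lambda_\phi$. To view them as points of $E$, one needs $\Lambda_\phi$ to be commensurable with $q^\Z$. Over $\Q$ this was proved by Darmon \cite{dar}, using the work of Greenberg and Stevens \cite{gs}. The quaternionic and totally real analogues, conjectured by M.~Greenberg \cite{gre}, are treated in \cite{dg,lrv,gr}. The statement was conjectured for imaginary quadratic fields by Trifkovi\'c \cite{tri}, and for general number fields by Guitart, Masdeu and \c Seng\"un \cite{gms1,gms2}.

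\subsection{Statement of theorem}

\begin{theoA}[Theorem \ref{theo:main}]
For every continuous homomorphism $\lambda:F_\p^\times\to\overline\Q_p$,
\[
\LL_\lambda(\pi)=\lambda(q)/\ord(q).
\]
Consequently $\Lambda_\phi$ is commensurable with $q^\Z$.
\end{theoA}

There is no condition on $p$, on its splitting in $F$, on $E[p]$, or on the reduction of $E$ at the other primes above $p$. Theorem A settles Trifkovi\'c's period conjecture, and the conjecture of Guitart, Masdeu and \c Seng\"un for the matrix algebra over a CM field. We do not treat division algebras or other base fields. The proof uses the vanishing theorem in the recent preprint \cite{ahtw}. It also uses Mok's classification \cite{mok}, whose remaining hypotheses are supplied by \cite{agi,hd}.

To our knowledge, earlier results over CM fields are of two kinds. Some concern base changes from totally real fields \cite{bw,geh}. Others differentiate along a Hida family \cite{gr}, and so see only those $\lambda$ in whose direction the family moves. Over a CM field the family has positive codimension in weight space and its direction is not known. The analogous result for $\GL_n$ over $\Q$ in \cite{bgw} assumes the non-abelian Leopoldt conjecture and a condition on tangent vectors for the same reason.

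\subsection{Relationship with exceptional zeros}
Suppose that $E$ has good ordinary or multiplicative reduction at all primes above $p$. Deppe \cite{dep} constructed a cyclotomic $p$-adic $L$-function $L_p(E,s)$, with period $\Omega$ and modified Euler factors $e(\pi_w,1)$.

\begin{theoB}
Let $S_p$ be the set of primes above $p$ of split multiplicative reduction, with Tate periods $q_w$, and put $n=|S_p|$. Then
\[
\frac{L_p^{(n)}(E,0)}{n!}=\prod_{w\in S_p}\frac{\log_p\Nm_{F_w/\Q_p}(q_w)}{\ord_w(q_w)}\prod_{w\mid p,\ w\notin S_p}e(\pi_w,1)\cdot\frac{L(E,1)}{\Omega}.
\]
\end{theoB}

With automorphic $\LL$-invariants in the first product, this formula is due to Spie\ss\ \cite{spi} over totally real fields and to Bergunde in general (see \cite[\S3.2]{geh}). So Theorem B follows at once from Theorem A.

\subsection{Methods}
The proof has three steps. In Section \ref{sec:operator} we realize the $\LL$-invariant as an eigenvalue of an operator $\LL$ on ordinary cohomology. It satisfies $y\LL=U-1$, where $y$ is a weight variable. It is defined whenever the spherical cohomology vanishes, even if $y$ is a zero divisor.

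In Section \ref{sec:unitary} we exhibit the ordinary cohomology of $\GL_2$ as a quotient of a middle degree cohomology group of $\mathrm U(2,2)$, compatibly with $\LL$. That group is torsion-free, so the argument of Greenberg and Stevens computes $\LL$ on it. The use of the other $p$-adic places to shift a boundary class into the middle degree comes from \cite{acc,cn,ahtw}. It requires $p$ to have enough places in $F^+$.

In Section \ref{sec:descent} we remove this requirement by a cyclic base change. As in \cite{geh}, we compare $\LL$-invariants through the Artin formalism, using the cocycles of \cite{spi}. The simultaneous non-vanishing that we need comes from a congruence of the kind used in \cite{fkk}. An auxiliary tame prime gives access to every $\lambda$.

\subsection{Notations}
Let $\fo\subset F_\p$ be the ring of integers and $\varpi$ a uniformizer. We fix $\overline\Q_p\simeq\mathbf C$ and a finite extension $L/\Q_p$, enlarged when necessary, with ring of integers $\OO$. Put $D=L/\OO$. On $\OO$-modules, $(-)^\vee$ is the Pontryagin dual. Uniformizers correspond to geometric Frobenius elements, and the cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$.

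Put $R=\OO[[y,z]]$, and let $R^\dagger$ be the ring of germs of $L$-analytic functions at $y=z=0$. It is henselian and flat over $R$. If a commutative Hecke algebra acts on a finite $R$-module $B$, then $B\otimes_RR^\dagger$ is the direct sum of its localizations $B_x$ at finitely many eigensystems $x$. If $y$ and $z$ kill $B$, then $B_x$ is a generalized eigenspace in $B[1/p]$.

\section{Reminders}

\subsection{$S$-arithmetic cohomology}\label{subsec:hida}
Let $H$ be a linear algebraic group over a number field $k$, with $H(k\otimes\mathbf R)$ connected. Let $S$ be a set of $p$-adic places and $K^S\subset H(\A_k^{S,\infty})$ a neat compact open subgroup. For a torsion $\OO[H(k)]$-module $V$ put
\[
\HH^i_H(V)=H_i\bigl(H(k),\Z[H(\A_k^{S,\infty})/K^S]\otimes V\bigr)^\vee.
\]
This is a contravariant $\delta$-functor with a Hecke action. If $J\subset H_S$ is compact open and $Y$ is a finite smooth $J$-module, then $\HH^i_H(\cInd_J^{H_S}Y)=H^i(X^H_{K^SJ},Y^\vee)$, where $X^H_{K^SJ}$ is the locally symmetric space.

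We use Hida theory in the following form (compare \cite{hid,mau}). Let $H$ be reductive, $Q=L_QN_Q\subset H_S$ parabolic, $K_Q\subset L_Q$ compact open, and $Y$ a finite smooth $K_Q$-module. Choose $J$ with an Iwahori decomposition and Levi part $K_Q$, such that $Y$ extends trivially across its unipotent parts. Let $t\in L_Q$ be central and contract $N_Q$, and put $J_n=t^nJt^{-n}$. Then
\begin{equation}\label{eqn:colimit}
\cInd_{\overline N_QK_Q}^{H_S}Y=\varinjlim_n\cInd_{J_n}^{H_S}Y.
\end{equation}
Here a function on $J_n$ is extended to $\overline N_QJ_n$, and the transition maps are the Hecke operator $[JtJ]$. Thus $\HH^i_H$ of the left side is the ordinary part of $H^i(X^H_{K^SJ},Y^\vee)$, and is finite.

Now let $Y$ be dual to $R$, $\OO[[y]]$ or $\OO[[z]]$, with $K_Q$ acting by a character. The long exact sequences and the topological Nakayama lemma show that the groups $\HH^i_H$ are finite $R$-modules. They also show that an eigensystem in the support occurs, in some degree, for the specialized character. If that character is a dominant algebraic weight $\mu$, the resulting cohomology is, after inverting $p$, the ordinary part of the cohomology of the algebraic local system dual to the one of highest weight $\mu$. All this applies equally to the Borel--Serre boundary.

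\subsection{Automorphic $\LL$-invariants}\label{subsec:Linv}
For a torsion $\OO[\SL_2(F_\p)]$-module $W$ put $A^i(W)=A^i_\Gamma(W)=H_i(\Gamma,W)^\vee$. A subscript $E$ denotes localization at the eigenvalues of $E$ for the Hecke operators of $\SL_2$. A quadratic twist changes neither these eigenvalues nor $q$. So we assume from now on that the reduction at $\p$ is split, and $\pi_\p$ is the Steinberg representation.

Put $\St=C^\infty(\PP^1(F_\p),D)/D$. For a continuous homomorphism $\lambda:F_\p^\times\to\OO$, consider the pairs $(\Phi,c)$ with $c\in D$ and $\Phi:F_\p^2\smallsetminus0\to D$ locally constant, such that
\[
\Phi(t\xi)=\Phi(\xi)+\lambda(t)c.
\]
Modulo the constant $\Phi$, they form an extension $0\to\St\to\EE_\lambda\to D\to0$. Its connecting map is
\[
c_\lambda:A^i(\St)\to A^{i+1}(D).
\]
Equivalently, $c_\lambda$ is the cup product with the class $b_\lambda$ of the same extension formed with continuous functions. Taking for $\lambda$ the identity of $F_\p^\times$ gives the class that defines $\Lambda_\phi$.

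Since $E$ has no complex multiplication, the adjoint lift of $\pi$ is cuspidal. By strong multiplicity one and \cite{ram}, only the finite order twists of $\pi$ contribute to the $E$-part of the cohomology of congruence subgroups. None of them is spherical at $\p$. Let $K_0,K_1$ be the maximal compact subgroups containing the Iwahori subgroup $\Iw$. The Bruhat--Tits tree gives an exact sequence
\[
0\to\cInd_{K_0}D\oplus\cInd_{K_1}D\to\cInd_{\Iw}D\to\St\to0,
\]
and therefore
\begin{equation}\label{eqn:tree}
A^i(\St)_E\xrightarrow{\ \sim\ }A^i(\cInd_{\Iw}D)_E=H^i(\Gamma\cap\Iw,L)_E.
\end{equation}

The map $c_{\ord}$ is bijective on $E$-parts. As $\pi$ occurs once in degree $r$, the operator $c_{\ord}^{-1}c_\lambda$ acts on its classes by a scalar $\LL_\lambda(\pi)$, linear in $\lambda$ (see \cite{spi} and \cite[\S2.2]{geh}). Those references use compact supports, which makes no difference at $\pi$. All twists of $\pi$ have the same restrictions to $\SL_2$, so $c_\lambda=\LL_\lambda(\pi)c_{\ord}$ on all of $A^r(\St)_E$.

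\subsection{The unitary group}
Let $G=\mathrm U(2,2)$ be the quasi-split unitary group of $F/F^+$. Let $P=MN$ be its Siegel parabolic, with $M=\mathrm{Res}_{F/F^+}\GL_2$ embedded through the upper left block. The spaces $X^G_K$ have complex dimension $d=4r$. On $G$ we use only Hecke operators at places split in $F$. Galois representations are normalized so that the trivial representation has $1\oplus\varepsilon^{-1}\oplus\varepsilon^{-2}\oplus\varepsilon^{-3}$.

Let $\ell_0\ne p$ be a prime totally split in $F$. In terms of Satake parameters at the places $w\mid\ell_0$ of $F^+$, put $\Delta=\prod_w\prod_{i\ne j}(X_{w,i}/X_{w,j}-\ell_0)$.

\begin{theo}[{\cite[\S2.2]{ahtw}}]
A non-zero integer multiple $T$ of a power of $\Delta$ kills $H^i(X^G_K,\OO/p^j)$ for all $i<d$, all $j$, and all $K$ which are hyperspecial above $\ell_0$ and sufficiently small elsewhere.
\end{theo}

The theorem is stated there for the similitude Shimura variety, in which $X^G_K$ is open and closed.

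\begin{coro}\label{coro:vanishing}
Fix $K^S$ hyperspecial above $\ell_0$. After $T$ is replaced by a power, it kills $\HH^i_G(V)$ for all $i<d$ and all smooth torsion representations $V$ of $G_S$. It also kills the Borel--Moore homology $H^{\mathrm{BM}}_i(X^G_{K^SJ},Y)$ for all $i>d$, $J$ and $Y$.
\end{coro}

\begin{proof}
Resolve $V$ by direct sums of representations $\cInd_J\OO/p^j$, and use the Hochschild--Serre spectral sequence to shrink $K^S$. The second claim follows from the first by Poincar\'e duality, since $\Delta$ is invariant under inversion of the Satake parameters.
\end{proof}

\begin{theo}[{\cite{mok,car}}]\label{theo:galois}
Let $\Pi$ be a cohomological cuspidal representation of $G$, unramified above $\ell_0$, on which $T$ is non-zero. There is a representation $\rho_\Pi:G_F\to\GL_4(\overline\Q_p)$ matching its Hecke eigenvalues. It is de Rham, with weights given by the infinitesimal character. The $L$-parameter of $\Pi_v$ is tempered, and its Tate-normalized base change is the Frobenius-semisimple Weil--Deligne representation of $\rho_\Pi|_{G_{F_\p}}$.
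\end{theo}

The condition on $T$ ensures that Mok's global parameter is generic, so that \cite{car} applies to twists of its cuspidal constituents.

\section{An operator on ordinary cohomology}\label{sec:operator}

Fix an embedding $\sigma:F_\p\to L$ and a large, highly divisible integer $h$. Define $\lambda_0:F_\p^\times\to\OO$ by $\lambda_0(\varpi)=0$ and $\lambda_0=2h\log\sigma$ on $\fo^\times$. As $\sigma$ varies, these homomorphisms and $\ord$ span all $\lambda$. For $u\in\fo^\times$ put
\[
\psi(u)^{1/2}=\exp(y\lambda_0(u)/2)\in\OO[[y]]^\times.
\]
At $y\in p\Z$ this character specializes to $\sigma^{hy}$.

Let $H^0\subset\GL_2(F_\p)$ be the subgroup of matrices with unit determinant. Let $\II$ be the space of locally constant, compactly supported functions $f:F_\p^2\smallsetminus0\to\OO[[y]]^\vee$ with $f(u\xi)=\psi(u)f(\xi)$ for $u\in\fo^\times$. It has commuting actions of $H^0/\fo^\times$ and of an operator $U$:
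\[
(gf)(\xi)=\psi(\det g)^{-1/2}f(\xi g),\qquad (Uf)(\xi)=f(\varpi\xi).
\]
It is compactly induced as in \eqref{eqn:colimit}, from the character $\psi(t_1/t_2)^{1/2}$ of the diagonal units.

Multiplication by $y$ on $\II$ is surjective. Its kernel $\II_0$ consists of the $\fo^\times$-invariant $D$-valued functions. The map $\Sigma=\sum_{n\in\Z}U^n$ from $\II_0$ to $C^\infty(\PP^1(F_\p),D)$ is surjective with kernel $(U-1)\II_0$. Let $\NN\subset\II_0$ be the preimage of the constants. Then $\II_0/\NN=\St$, and we have an extension
\begin{equation}\label{eqn:N}
0\to\II_0\xrightarrow{U-1}\NN\xrightarrow{\ \Sigma\ }D\to0.
\end{equation}

\begin{lemm}\label{lemm:spherical}
The representation $\NN$ is a quotient of a direct sum of $\GL_2(F_\p)$-conjugates of $\Sph:=\cInd_{\GL_2(\fo)}^{H^0}D$.
\end{lemm}

\begin{proof}
Let $\NN'\subset\NN$ be spanned by the $D$-multiples of $1_{\Lambda\smallsetminus\varpi\Lambda}$, for lattices $\Lambda\subset F_\p^2$. It is such a quotient, and it surjects onto $D$. If $\Lambda\supsetneq\Lambda'\supsetneq\varpi\Lambda$, then
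\[
1_{\Lambda\smallsetminus\varpi\Lambda}-1_{\Lambda'\smallsetminus\varpi\Lambda'}=(1-U^{-1})1_{\Lambda\smallsetminus\Lambda'}.
\]
The multiples of the functions $1_{\Lambda\smallsetminus\Lambda'}$ span $\II_0$. So $\NN'$ contains $(U-1)\II_0$, and $\NN'=\NN$.
\end{proof}

Since $(U-1)\II_0\subset\NN$, there are two equivariant maps $\II\to\II/\NN$. One is the projection $\pr$. The other is given by $\theta(yf)=(U-1)f$.

\begin{defi}\label{defi:operator}
Let $\mathsf F$ be an additive contravariant functor such that $\pr^*:\mathsf F(\II/\NN)\to\mathsf F(\II)$ is bijective. We put $\LL=\theta^*\circ(\pr^*)^{-1}$.
\end{defi}

This endomorphism of $\mathsf F(\II)$ is natural in $\mathsf F$, commutes with $y$ and $U$, and satisfies $y\LL=U-1$.

\begin{prop}\label{prop:operator}
We have $A^i(\NN)_E=0$ for all $i$, so $\LL$ acts on $A^i(\II)_E$. If $A^r(\St)_E\neq0$, then $-\LL_{\lambda_0}(\pi)$ is an eigenvalue of $\LL$ on $A^i(\II)_E/y$ for $i=r$ or $i=r+1$.
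\end{prop}

\begin{proof}
The isomorphism \eqref{eqn:tree} factors through $A^i(\II_0)_E$, which injects into the target as its ordinary part. Hence $\Sigma^*:A^i(\St)_E\to A^i(\II_0)_E$ is bijective. This gives the first claim.

Put $\widetilde\KK=y^{-1}\NN$ and $\KK=\widetilde\KK/\NN$, the kernel of $y$ on $\II/\NN$. Both $\pr$ and $\theta$ map $\II_0$ to $\KK$. By the five lemma $\pr^*:A^i(\KK)_E\to A^i(\II_0)_E$ is bijective. So $\LL$ acts on the exact sequence
\[
0\to A^r(\II)_E/y\to A^r(\II_0)_E\to A^{r+1}(\II)_E[y]\to0.
\]
An eigenvalue on the last term is also one on $A^{r+1}(\II)_E/y$, by Nakayama's lemma. It therefore suffices to prove that $c_{\lambda_0}=-c_{\ord}\circ\LL$, when the middle term is identified with $A^r(\St)_E$.

Let $e$ be the class of \eqref{eqn:N}. The map $f\mapsto(-\sum_nnU^nf,\Sigma f)$ sends $\NN$ to $\EE_{\ord}$ and $(U-1)f$ to $(\Sigma f,0)$. Thus $[\EE_{\ord}]=\Sigma_*e$.

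Next let $\tilde e$ be the extension given by the surjection $\widetilde\KK\to D$, $f\mapsto\Sigma yf$. Its kernel consists of the elements
\[
f=(U-1)f'+f'',\qquad f'\in\II[y^2],\quad f''\in\II_0.
\]
Multiplication by $y$ maps $\tilde e$ to $e$, and induces $\alpha(f)=yf'$ on kernels. An element of $\II[y^2]$ has the form $f_0+f_1y^{-1}$, with $f_1\in\II_0$ and $f_0(u\xi)=f_0(\xi)+\lambda_0(u)f_1(\xi)$. So $\Sigma$ maps $\tilde e$ to $\EE_{\lambda_0}$, and induces $\beta(f)=\Sigma f''$ on kernels.

Let $\iota:\St\to\KK$ be the inclusion. On the kernel of $\tilde e$, the projection $\widetilde\KK\to\KK$ equals $\theta\alpha+\iota\beta$. The pushout of $\tilde e$ along a map that extends to $\widetilde\KK$ is split. Hence $\theta_*e+\iota_*[\EE_{\lambda_0}]=0$. On connecting maps this reads $c_{\ord}(\Sigma^*)^{-1}\theta^*+c_{\lambda_0}\iota^*=0$. Since $\pr=\iota\Sigma$ on $\II_0$, this is the required identity.
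\end{proof}

\section{The period formula under a degree condition}\label{sec:unitary}

\begin{theo}\label{theo:degree}
Suppose that there is a set $S\ni v$ of $p$-adic places of $F^+$ such that
\[
m:=\sum_{v'\mid p,\ v'\notin S}[F^+_{v'}:\Q_p]\qquad\text{satisfies}\qquad r+2\le4m\le2r-1.
\]
Then $\LL_\lambda(\pi)=\lambda(q)/\ord(q)$ for all $\lambda$.
\end{theo}

We fix such an $S$ for this section, and put $s=\dim_{\Q_p}N_S=d-4m$.

\subsection{Two functors}
Choose a neat subgroup $K_M=K_M^S\times K'$ of $\GL_2(\A_F^{\p,\infty})$ fixing a non-zero vector of $\pi$. Here $K'$ is the factor at the primes above $S$ other than $\p$. Put $Z=\OO_F^\times\cap K_M$. By Chevalley's theorem on units, a congruence condition on the determinant at auxiliary primes arranges that $\OO_F^\times\cap\det K_M=Z^2$. Choose a neat level $K^S$ for $G$ whose intersection with $P$ has the form $K^S_M\ltimes K_N$. All Hecke operators, including $T$, are taken outside a sufficiently large finite set of bad primes.

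Put $M^0=H^0\times K'$ and $\nu=\Nm_{F_S/\Q_p}\circ\det$. The determinant of $M_S$ acting on $N_S$ is $\nu^2$, and we put $\omega=\nu^2|\nu|_p^2$. Let $W$ be a smooth torsion representation of $H^0/\fo^\times$. Let $W^\flat=\Hom_{\mathrm{cts}}(\OO[[z]],W)$, with the action of $M^0$ twisted by $\exp(hz\log\nu)$. Define
\[
\mathbf W=\cInd_{M^0}^{M_S}W^\flat,\qquad V(W)=\Ind_{\overline P_S}^{G_S}(\mathbf W\otimes\omega^{-1}),
\]
\[
C^i(W)=\HH^i_M(\mathbf W),\qquad B^i(W)=\HH^i_G(V(W)).
\]
For $W=\II$, $\II_0$, or a representation compactly induced from $D$, these representations have the form studied in Section \ref{subsec:hida}. So $B^i(W)$ and $C^i(W)$ are finite over $R$. The same follows for $W=D$ by using the tree, and then for $\NN$ and $\II/\NN$ by \eqref{eqn:N}.

\begin{lemm}\label{lemm:kunneth}
There are finitely many groups $\Gamma_j$ and isomorphisms
\[
C^n(W)[1/p]\simeq\bigoplus_j\bigoplus_{i=1}^{r-1}A^{n-i}_{\Gamma_j}(W)[1/p]^{\oplus\binom{r-2}{i-1}},
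\]
natural in $W$ and equivariant for the Hecke operators of $\SL_2$.
\end{lemm}

\begin{proof}
By the choice of $K_M$, the stabilizers in $\GL_2(F)$ of the points of $\GL_2(\A_F^\infty)/K_MH^0$ have the form $\Gamma_j\times Z$. So $C^n(W)=\bigoplus_jH_n(\Gamma_j\times Z,W^\flat)^\vee$. The group $Z\simeq\Z^{r-1}$ acts only through the twist, and $\Gamma_j$ acts only through $W$.

The set $S$ is a non-empty proper subset of the $p$-adic places. By Dirichlet's unit theorem $\log\nu$ is therefore non-zero on $Z$. The Koszul complex computing the cohomology of $Z$ in $\OO[[z]]$ is thus the tensor product of an exterior algebra on $r-2$ generators with $[\OO[[z]]\xrightarrow{cz}\OO[[z]]]$, for some non-zero $c\in\OO$. The lemma follows from the K\"unneth formula.
\end{proof}

By Nakayama's lemma and Section \ref{subsec:Linv}, $C^n(\II)_E$ is a sum of localizations $C^n(\II)_x$, where $x$ is the $\GL_2$-eigensystem of a finite order twist $\pi\otimes\chi$. Fix such an $x$. We also write $x$ for the eigensystem of $G$ obtained by unnormalized induction from $P$. Its Galois representation is
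\[
\rho_x=\rho'\oplus\rho'',\qquad\rho'=H^1(E_{\overline F},L)\otimes\chi\varepsilon^{-2},\qquad\rho''=(\rho')^{c,\vee}\otimes\varepsilon^{-3}.
\]
The summands have Hodge--Tate weights $\{-2,-3\}$ and $\{0,-1\}$. Their Frobenius eigenvalues above $\ell_0$ have absolute values $\ell_0^{5/2}$ and $\ell_0^{1/2}$. Hence $T(x)\ne0$.

\subsection{Restriction to the boundary}

\begin{prop}\label{prop:boundary}
There is a Hecke-equivariant map $B^d(W)[1/p]\to C^{4m}(W)[1/p]$, natural in $W$, which induces a surjection $B^d(\II)_x\to C^{4m}(\II)_x$.
\end{prop}

\begin{proof}
Let $V^\circ=C_c^\infty(N_S,\mathbf W\otimes\omega^{-1})$ be the subspace of $V(W)$ supported on the open cell. It is $P_S$-stable, so there is a restriction map $B^d(W)\to\HH^d_P(V^\circ)$.

We first compute the target. The $N(F^+)$-homology of $\Z[N(\A^{S,\infty})/K_N]\otimes V^\circ$ is a direct limit, over shrinking lattices $N'\subset N_S$, of the homology of the groups $N(F^+)\cap K_NN'$. The transition maps are transfers. The $p$-adic completion of such a group is $N'\oplus N''$, with $N''$ independent of $N'$. The transfer from $N'$ to $pN'\simeq N'$ multiplies $\bigwedge^iN'$ by $p^{s-i}$. So only $i=s$ survives, and $M_S$ acts on the limit by $\omega$.

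The Hochschild--Serre spectral sequence for $\HH^*_P(V^\circ)$ therefore has rows $j\geq s$, and its row $j=s$ is $C^*(W)$. We separate the rows by Lieberman's trick. Let $n\neq p$ be a bad prime. The automorphism of $P$ which is trivial on $M$ and multiplies $N$ by $n$ commutes with the Hecke operators, and acts on row $j$ by $n^j$. So $C^{4m}(W)[1/p]$ is naturally the direct summand of $\HH^d_P(V^\circ)[1/p]$ on which it acts by $n^s$. This defines the map.

Now take $W=\II$, and let $P(F^+)$ act on $\Div=\Z[\PP^1(F)]$ through $M$. We claim that
\begin{equation}\label{eqn:claim}
T\cdot\ker\bigl(\HH^d_P(V^\circ)\to\HH^d_P(\Div\otimes V^\circ)\bigr)\subset\text{image of }B^d(\II).
\end{equation}
Dually, we must show that if a homology class $\gamma$ for $(P,V^\circ)$ dies in the homology of $(G,V(\II))$, then $T\gamma$ comes from the homology of $(P,\Div\otimes V^\circ)$.

By \eqref{eqn:colimit}, the inclusion $V^\circ\subset V(\II)$ is a direct limit of inclusions $\cInd_{J\cap P_S}^{P_S}Y\subset\cInd_J^{G_S}Y$. So we may suppose that $\gamma\in H_d(X^P,Y)$ dies in $H_d(X^G,Y)$ at a finite level. Its image in $H_d(\partial X^G,Y)$ then comes from $H^{\mathrm{BM}}_{d+1}(X^G,Y)$, and so is killed by $T$. Since $X^P$ is open in the Borel--Serre boundary $\partial X^G$, the class $T\gamma$ dies in $H_d^{\mathrm{BM}}(X^P,Y)$. Thus it comes from the boundary of $X^P$, whose homology is computed by the coefficients $\Div$. This proves \eqref{eqn:claim}.

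The separation of rows applies equally to $\Div\otimes V^\circ$. It remains to see that $\HH^*_M(\Div\otimes\mathbf W)_x=0$. By Nakayama's lemma this can be checked at $y=z=0$. There it holds because the cuspidal eigensystem $x$ does not occur in $H^*(\partial X^M,L)$.
\end{proof}

\subsection{Classical points near $x$}
Choose $g_0$ in the inertia group at $\p$, with $\chi(g_0)=1$, such that $u=\varepsilon(g_0)$ is not a root of unity and $u^{-2},u^{-3}$ are simple eigenvalues of $\rho_x(g_0)$. This is possible because, by Sen's theorem, the Zariski closure of the image of inertia contains the Hodge--Tate cocharacter. These two eigenvalues belong to $\rho'$. They are the only pair of eigenvalues with product $u^{-5}$.

\begin{lemm}\label{lemm:limit}
Let $\rho_n$ be four-dimensional representations of $G_F$ whose traces converge uniformly to $\tr\rho_x$. For large $n$, let $e_1,e_2$ be the projectors onto the eigenlines of $\rho_n(g_0)$ whose eigenvalues tend to $u^{-2},u^{-3}$. Put $e=e_1+e_2$. In suitable bases of these two lines, $e\rho_ne$ converges uniformly to $\rho'$.
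\end{lemm}

\begin{proof}
The $e_i$ are polynomials in $\rho_n(g_0)$ with convergent coefficients. So traces of words in the $e_i$ and in group elements converge uniformly to the same traces for $\rho_x$. As $\rho'$ is irreducible, there are $\gamma,\gamma'\in G_F$ with $\tr(e_1\gamma e_2\gamma')\ne0$ for $\rho_x$. If $v_1$ spans the first line, the matrix of $ege$ in the basis $v_1,e_2\gamma'v_1$ is
\[
\begin{pmatrix}\tr(e_1g)&\tr(e_1ge_2\gamma')\\ \tr(e_1\gamma e_2g)/\tr(e_1\gamma e_2\gamma')&\tr(e_2g)\end{pmatrix}.\qedhere
\]
\end{proof}

Let $W$ be $\II$ or $\Sph$. Consider eigensystems $x_n$ in the support of $B^d(W)$, with values in a fixed finite extension of $L$, and of weights $(y_n,z_n)\in(p\Z)^2$. We require $0<y_n\le z_n$ if $W=\II$, and $0=y_n<z_n$ if $W=\Sph$. We say that the $x_n$ \emph{approximate $x$} if the weights tend to $0$ $p$-adically and $x_n\to x$ uniformly on the Hecke algebra. For $W=\II$ we include an eigenvalue of $U$ in $x_n$. We then let $\psi_n$ be the character of $F_\p^\times$ which specializes $\psi$ on $\fo^\times$ and has $\psi_n(\varpi)=U(x_n)$.

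\begin{prop}\label{prop:classical}
Suppose that the $x_n$ approximate $x$. Along a subsequence, there are two-dimensional representations $\rho'_n$ of $G_{F_\p}$ which converge uniformly to $\rho'|_{G_{F_\p}}$ and have the following properties.
\begin{enumerate}
\item If $W=\II$, then $\rho'_n$ is upper triangular, and the ratio of its diagonal characters is $\varepsilon\psi_n$.
\item If $W=\Sph$, then $\rho'_n$ is crystalline.
\end{enumerate}
\end{prop}

\begin{proof}
Put $a=hy_n$ and $k=hz_n-2$. The specialized character is a dominant algebraic weight, so $x_n$ occurs in the ordinary cohomology of an algebraic local system. The Hodge--Tate weights prescribed by its infinitesimal character are $\{0,-1,-2,-3\}$ at the embeddings outside $S$, and
\begin{equation}\label{eqn:weights}
\{k+a,\ k-a-1,\ -k-2,\ -k-3\}\quad\text{at }\sigma.
\end{equation}

\emph{Step 1: $x_n$ is cuspidal for large $n$.} By Franke's theorem \cite{fra}, it suffices to rule out infinitely many $x_n$ being induced from cuspidal representations of a proper Levi subgroup, with matching infinitesimal character.

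Suppose that the Levi subgroup has a factor $\GL_1$. Then there is a character of $G_F$ whose Frobenius values are roots of the Hecke polynomials of $x_n$. These characters are unramified at the good primes and take values in a fixed field, so a subsequence converges. It follows that $\rho_x(g)$ has the eigenvalue $1$ for every $g$ in the closed commutator subgroup of $G_F$. But by Serre's open image theorem \cite{ser}, the $g$ with this property have measure zero in that subgroup.

Suppose that the Levi subgroup is $M$. By \cite{hltt}, $x_n$ has a Galois representation $\varrho_n\oplus\varrho_n^{c,\vee}\varepsilon^{-3}$. Since $\rho'$ is irreducible, the two lines of Lemma \ref{lemm:limit} lie in the same summand for large $n$. We may call it $\varrho_n$. Then the algebraic Hecke character $\det\varrho_n$ converges uniformly to $\chi^2\varepsilon^{-5}$. Its weights $m_\tau$ outside $S$ lie in a finite set, so they eventually equal $-5$. By purity $m_\tau+m_{\bar\tau}=-10$ for all $\tau$.

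Now $m_\sigma$ is the sum of two of the weights \eqref{eqn:weights}. If $m'_\sigma$ is the sum of the other two, then $m_{\bar\sigma}=-6-m'_\sigma$. Thus $m_\sigma-m'_\sigma=-4$. But this difference is one of $\pm(4k+4)$, $\pm(2a+2)$, $\pm2a$. That is impossible, since $k$ is large and $a$ is zero or large.

\emph{Step 2: the ordinary subrepresentation.} For large $n$, the system $x_n$ thus comes from a cuspidal $\Pi$, and $T(x_n)\ne0$. So Theorem \ref{theo:galois} applies. Since $x_n$ is ordinary, the Jacquet module of $\Pi_v$ along $P$ has a constituent whose central character becomes unit-valued after multiplication by the algebraic weight. Let $\pi_0$ be its component on $\GL_2(F_\p)$. If $W=\Sph$, then $\pi_0$ is spherical. If $W=\II$, it is a constituent of an unramified principal series, whose two characters become unit-valued characters $\delta_1,\delta_2$ with $\delta_1/\delta_2=\psi_n$.

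It follows that the Newton and Hodge polygons of $\rho_\Pi|_{G_{F_\p}}$ meet at abscissa $2$, and also at $1$ if $W=\II$. These are break points of the Hodge polygon. Weak admissibility then gives a two-dimensional semistable subrepresentation $\rho_n'$, with determinant $\varepsilon^{2k-1}$ on inertia. For $W=\II$ it is an extension of $\delta_2\varepsilon^{-1}$ by $\delta_1$.

Since $\det\rho'_n(g_0)\to u^{-5}$, the space of $\rho'_n$ is the image of the projector $e$ in Lemma \ref{lemm:limit}. This gives the convergence. It also gives (1), because $\delta_1(g_0)\to u^{-2}$.

\emph{Step 3: monodromy.} Let $W=\Sph$, and suppose that $\rho'_n$ has non-zero monodromy. The other two Frobenius slopes are far from those of $\rho'_n$, since $k$ is large. So the $L$-parameter of $\Pi_v$ comes from a representation of $M_v$ whose component at $\p$ is a twist of the Steinberg representation, and $\Pi_v$ is a constituent of its induction. By the geometric lemma, this representation of $M_v$ is the only constituent of the Jacquet module with ordinary central character. That contradicts the sphericity of $\pi_0$, and proves (2).
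\end{proof}

\begin{lemm}\label{lemm:approx}
Let $W$ be $\II$ or $\Sph$. Let $\mathbf T$ be a commutative $R^\dagger$-algebra of endomorphisms of $B^d(W)_x$ containing the Hecke operators, and also $U$ if $W=\II$. Every maximal ideal of $\mathbf T$ is a limit of points of $\mathbf T$ which approximate $x$.
\end{lemm}

\begin{proof}
Let $f\ne0$ lie in $R$, or in $\OO[[z]]$ if $W=\Sph$. It is surjective on $V(W)$, so $B^d(W)[f]$ is a quotient of $\HH^{d-1}_G(V(W)[f])$. By Corollary \ref{coro:vanishing} it is killed by $T$. Hence $B^d(W)_x$ is torsion-free over the ring of germs in the relevant variables.

Each local factor of $\mathbf T$ therefore spreads out to a finite surjective cover of a small polydisc, with one point above the origin. Choose points above a sequence of weights of the required kind tending to $0$. They have bounded degree and converge to that point. The convergence is uniform on the Hecke algebra, whose image is contained in a finite $R$-module.
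\end{proof}

\begin{coro}\label{coro:Lexists}
We have $B^{d-1}(\NN)_x=B^d(\NN)_x=0$. Hence $\LL$ acts on $B^d(\II)_x$.
\end{coro}

\begin{proof}
Suppose that $B^d(\Sph)_x\ne0$. By Lemma \ref{lemm:approx} and Proposition \ref{prop:classical}(2), the adjoint of $\rho'|_{G_{F_\p}}$ is a uniform limit of crystalline representations with weights in $[-1,1]$. Such a limit is crystalline \cite{liu}. This is false for a Tate curve. So some element of the Hecke algebra over $R$, non-zero at $x$, kills $B^d(\Sph)$.

Conjugates of $\Sph$ have isomorphic images under $V$. By Lemma \ref{lemm:spherical} and Corollary \ref{coro:vanishing}, $B^d(\NN)$ maps to a product of copies of $B^d(\Sph)$ with kernel killed by $T$. Thus $B^d(\NN)_x=0$. Finally, $T$ kills $B^{d-1}(\NN)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:degree}]
Put $l=-\LL_{\lambda_0}(\pi)$. By Proposition \ref{prop:operator}, it is an eigenvalue of $\LL$ on $A^i_{\Gamma_j}(\II)_E/y$ for some $j$ and some $i\in\{r,r+1\}$. The degree condition says that $1\le4m-i\le r-1$ for both values of $i$. By Lemma \ref{lemm:kunneth}, $l$ is an eigenvalue on $C^{4m}(\II)_x/(y,z)$ for some $x$. By Proposition \ref{prop:boundary}, Corollary \ref{coro:Lexists} and the naturality of $\LL$, it is an eigenvalue on $B^d(\II)_x/(y,z)$.

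Lemma \ref{lemm:approx} now gives points $x_n$ approximating $x$ with $\LL(x_n)\to l$. Since $U(x_n)=1+y_n\LL(x_n)$, we have
\[
(\psi_n-1)/y_n\longrightarrow\lambda:=\lambda_0+l\ord
\]
uniformly on $G_{F_\p}$. By Proposition \ref{prop:classical}(1), after twisting we get representations
\[
\begin{pmatrix}\varepsilon\psi_n&\kappa_n\\0&1\end{pmatrix}\longrightarrow\begin{pmatrix}\varepsilon&\kappa\\0&1\end{pmatrix},
\]
where $\kappa$ represents a non-zero multiple of the Kummer class of $q$.

View $\kappa_n/y_n$ as a cochain with values in $L(1)$. Its coboundary is
\[
(g,g')\mapsto-\frac{\psi_n(g)-1}{y_n}\,\varepsilon(g)\kappa_n(g'),
\]
which converges to $-\lambda\cup\kappa$. Coboundaries form a closed subspace, since $H^2(G_{F_\p},L(1))$ is finite-dimensional. So $\lambda\cup\kappa=0$, and local class field theory gives $\lambda(q)=0$. This says that $\LL_{\lambda_0}(\pi)=\lambda_0(q)/\ord(q)$. The theorem follows by varying $\sigma$.
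\end{proof}

\section{Removal of the degree condition}\label{sec:descent}

\subsection{Stickelberger elements}
We recall the formalism of \cite{spi,dep,bg} (see also \cite[\S2]{geh}). Let $k$ be $F$ or a cyclic CM extension in which $\p$ splits completely. Let $\pi_k$ be the base change of $\pi$, and put $r_k=[k:\Q]/2$. In this section $S$ is either empty or the set of primes of $k$ above $\p$. Embed $k^\times$ in $\PGL_2(k)$ as the diagonal torus. For $w\in S$ identify $\pi_{k,w}$ with $C_c^\infty(k_w)$, on which $a\in k_w^\times$ acts by $(af)(x)=f(x/a)$.

A pure tensor $f$ in a $\overline\Q$-model of $\pi_k^{S,\infty}$, fixed by $K$, defines a modular symbol
\[
\kappa_f\in H^{r_k-1}\Bigl(\PGL_2(k),\Hom\bigl(\Div^0\PP^1(k)\otimes\Z[\PGL_2(\A_k^{S,\infty})/K]\otimes C_c^\infty(k_S,\Z),\overline\Q\bigr)\Bigr).
\]
It has bounded denominators, with one bound for all translates of $f$. In particular it can be paired with continuous $p$-adic functions on $k_S$. At each $w\in S$ we have $\kappa_f\cup b_\lambda=\LL_\lambda(\pi_k)\,\kappa_f\cup b_{\ord}$, with the $\LL$-invariant taken at $w$.

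We evaluate $\kappa_f$ on the divisor $(0)-(\infty)$ and restrict it to $k^\times$. Let $\mathcal V\subset\prod_{w\notin S}\OO_{k_w}^\times$ be a small open subgroup fixing $f$, of index $i(\mathcal V)$. The fundamental classes of the groups of $S$-units add up to a class
\[
\vartheta\in H_{r_k-1+|S|}\bigl(k^\times,\Z[(\A_k^{S,\infty})^\times/\mathcal V]\bigr).
\]

Let $\alpha$ be a Hecke character of finite order, trivial on $\mathcal V$. For $w\in S$, twist the action on $C_c^\infty(k_w)$ by $\alpha_w$, and let $f_w$ be invariant under the units for this action. Let $e(f_w)$ be the cocycle on $k_w^\times$ which vanishes on the units and takes the value $-f_w$ at $\varpi$. Hecke's integral gives the interpolation formula
\begin{equation}\label{eqn:interpolation}
\Bigl\langle\kappa_f\cup\alpha^S\cup\bigcup_{w\in S}e(f_w),\vartheta\Bigr\rangle=C\,i(\mathcal V)\prod_{w\nmid\infty}Z_w(f_w,\alpha_w).
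\end{equation}
Here $C\ne0$ depends only on $\pi_k$ and $S$. The $Z_w$ are the local zeta integrals at the centre, and their product is regularized by $L(1/2,\pi_k\otimes\alpha)$. We write $\Theta(f,\alpha)$ for this number when $f_w=\alpha_w1_{\OO_{k_w}^\times}$ for all $w\in S$.

We call $f$ a \emph{test vector} for $\alpha$ if $Z_w(f_w,\cdot)$ is the local $L$-factor at every unramified twist of $\alpha_w$, for all $w\notin S$. Twisted newvectors are test vectors. To \emph{modify} $f$ at a good prime $w$ means to translate $f_w$ by $\left(\begin{smallmatrix}1&\varpi_w^{-1}\\0&1\end{smallmatrix}\right)$ and to replace $\mathcal V_w$ by the principal units. If $\alpha_w=1$, this changes the local factor $L_w$ in \eqref{eqn:interpolation} to
\begin{equation}\label{eqn:modify}
(\Nm w-1)(L_w-1)-1=(a_w(E)-2)L_w.
\end{equation}

\subsection{Two auxiliary choices}

\begin{lemm}\label{lemm:field}
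There are a finite order Hecke character $\chi$ with $\chi_\p=1$, a prime $\ell$, and a cyclic CM extension $F'/F$ of degree $\ell$, with the following properties.
\begin{enumerate}
\item $\p$ splits completely in $F'$, and the degree condition of Theorem \ref{theo:degree} holds for $F'$ at each prime above $\p$.
\item $L(1/2,\pi\otimes\chi\eta)\ne0$ for every character $\eta$ of $\mathrm{Gal}(F'/F)$.
\end{enumerate}
\end{lemm}

\begin{proof}
A cuspidal representation of $\GL_2$ which is not self-contragredient has a quadratic twist with non-zero central value, whose components at finitely many places can be prescribed \cite[Theorem A]{fh}. Apply this to the twist of $\pi$ by a cubic character trivial at $\p$. We obtain $\chi$ with $\chi_\p=1$ and $L(1/2,\pi\otimes\chi)\ne0$. Take $S=\emptyset$ and a test vector $f$ for $\chi$. Choose a large prime $\ell\geq7$ at which $\kappa_f$ is integral and $\Theta(f,\chi)$ is a unit.

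Let $\widetilde F$ be the Galois closure over $\Q$ of the field cut out by $\chi$. By \cite{ser}, the absolute Galois group of $\widetilde F(\mu_\ell,p^{1/\ell})$ acts on the $\ell$-torsion of each of the $2r$ conjugates of $E$ through all of $\SL_2(\mathbf F_\ell)$. The elements of $\SL_2(\mathbf F_\ell)$ of trace $2$ have proportion $\ell/(\ell^2-1)<1/2r$. So there is a good rational prime $t$, totally split in $\widetilde F(\mu_\ell,p^{1/\ell})$, with $a_w(E)\not\equiv2\bmod\ell$ for all primes $w\mid t$ of $F$.

Let $K$ be the subfield of $\Q(\mu_t)$ of degree $\ell$, and put $F'=FK$. Then $K$ is totally real and $p$ splits completely in it. Choose $j$ with $\ell+2\le4j\le2\ell-1$. Omit the places above $j$ of the $p$-adic primes of $K$, not including the one under the given prime. This gives $m=jr$ in a field of degree $\ell r$, which proves (1).

Let $f^t$ be $f$ modified at all $w\mid t$. As $\eta\equiv1$ modulo any prime above $\ell$, we have the congruence
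\[
\Theta(f^t,\chi\eta)\equiv\Theta(f^t,\chi)=\Theta(f,\chi)\prod_{w\mid t}(a_w(E)-2)\not\equiv0.
\]
By \eqref{eqn:interpolation} this proves (2).
\end{proof}

\begin{lemm}\label{lemm:tame}
Let $\lambda:F_\p^\times\to\Z_p$ be a continuous homomorphism. After $\lambda$ is replaced by a non-zero multiple, there are good primes $\fq_n$ and characters $\xi_n:F^\times\backslash\A_F^\times\to\Z/p^n$ such that:
\begin{enumerate}
\item $\xi_n$ is unramified outside $\p\fq_n$ and equals $\lambda$ modulo $p^n$ on $F_\p^\times$;
\item $\fq_n$ splits completely in $F'$, and $\chi_{\fq_n}=1$;
\item $a_{\fq_n}(E)-2$ converges $p$-adically to a non-zero limit.
\end{enumerate}
\end{lemm}

\begin{proof}
Put $\mathcal U=\OO_F[1/\p]^\times$. Let $F_\infty$ be generated by $F'$, $\mu_{p^\infty}$ and the field cut out by $\chi$. The Kummer map $G_{F_\infty}\to\Hom(\mathcal U,\Z_p(1))$ has open image. Fix a generator of $\Z_p(1)$. After scaling $\lambda$, some $g\in G_{F_\infty}$ maps to $\lambda|_{\mathcal U}$. The field $F_\infty(\mathcal U^{1/p^\infty})$ is solvable over $F$, so the image of its absolute Galois group on $T_pE$ contains an open subgroup of $\SL_2(\Z_p)$. We may therefore arrange that $\tr(g\mid T_pE)\ne2$.

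Choose $\fq_n$ with arithmetic Frobenius tending to $g$ fast enough. Then (2) and (3) hold, and the $p^n$-th power residue symbol at $\fq_n$ agrees with $\lambda$ on $\mathcal U$. So $\lambda$ minus this symbol is a character of $F_\p^\times\times\prod_{w\ne\p}\OO_{F_w}^\times$ which is trivial on $\mathcal U$. Its product with the class number of $F$ extends to the id\`ele class group.
\end{proof}

\subsection{The main theorem}

\begin{theo}\label{theo:main}
For every $\lambda$ we have $\LL_\lambda(\pi)=\lambda(q)/\ord(q)$, and $\Lambda_\phi$ is commensurable with $q^\Z$.
\end{theo}

\begin{proof}
By linearity, it suffices for the first claim to show that $\LL_\lambda(\pi)=0$ when $\lambda$ is $\Z_p$-valued and $\lambda(q)=0$. Take $\chi$, $F'$, $\fq_n$ and $\xi_n$ as in Lemmas \ref{lemm:field} and \ref{lemm:tame}. The curve $E$ is modular over $F'$ by cyclic base change. By Theorem \ref{theo:degree}, $\LL_\lambda(\pi_{F'})=0$ at the primes above $\p$.

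Put $\Lambda_n=\OO[[X]]/((1+X)^{p^n}-1)$ and $\xi=(1+X)^{\xi_n}$. Let $S$ consist of the primes above $\p$. Fix test vectors for the characters $\chi\eta$ over $F$ and $\chi\circ\Nm$ over $F'$, and modify them at all primes above $\fq_n$. The construction of $\Theta$, applied to $\chi\eta\xi$ and $(\chi\xi)\circ\Nm$, gives elements $\Theta_\eta$ and $\Theta'$ of $\Lambda_n[1/p]$.

Apply \eqref{eqn:interpolation} at each character of $\Z/p^n$. The primes $\p$ and $\fq_n$ split in $F'$, and every $\chi\eta$ is trivial there. So the local factors at these primes match, and the Artin formalism gives
\begin{equation}\label{eqn:artin}
\Theta'=C'\prod_\eta\Theta_\eta,
\end{equation}
with $C'\ne0$ independent of $n$.

We now compute leading terms. The character $\xi_\p$ lifts to $(1+X)^\lambda$, with values in $\OO[[X]]$. The cocycle used at each prime of $S$ is $a\mapsto(a-1)(\xi_\p1_\fo)$, for the twisted action. After subtracting the coboundary of $1_\fo$, it becomes $X$ times the cocycle
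\[
a\mapsto(a-1)\Bigl(\frac{\xi_\p-1}{X}\,1_\fo\Bigr),
\]
whose values are continuous on $F_\p$. Modulo $X$ this is $a\mapsto(a-1)(\lambda1_\fo)$. Up to a sign independent of $\lambda$, the latter is the restriction of $b_\lambda$ to the torus. Indeed, $b_\lambda$ is the coboundary of the function $\lambda(x_1)-(\lambda1_\fo)(x_1/x_2)$ on $F_\p^2\smallsetminus0$.

Thus $\Theta'=X^\ell\Theta'^\natural$ and $\Theta_\eta=X\Theta_\eta^\natural$, where the denominators of $\Theta'^\natural$ and $\Theta^\natural_\eta$ are bounded independently of $n$. Their values at $X=0$ are, up to sign, the pairings formed with $b_\lambda$. Since $\LL_\lambda(\pi_{F'})=0$, we get $\Theta'^\natural(0)=0$.

The cocycle $a\mapsto(a-1)(\ord\cdot1_\fo)$ is $e(1_{\varpi\fo})$. The integral $Z_\p(1_{\varpi\fo},1)$ is a geometric series of positive terms, so it is non-zero. By \eqref{eqn:interpolation}, \eqref{eqn:modify} and Lemma \ref{lemm:field}(2),
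\[
\Theta_\eta^\natural(0)=C_\eta\,(a_{\fq_n}(E)-2)\,\LL_\lambda(\pi),
\]
with $C_\eta\ne0$ independent of $n$.

By \eqref{eqn:artin}, $X^\ell$ kills $\Theta'^\natural-C'\prod_\eta\Theta^\natural_\eta$. The annihilator of $X^\ell$ in the reduced ring $\Lambda_n$ is generated by $((1+X)^{p^n}-1)/X$, whose value at $X=0$ is $p^n$. Hence
\[
(a_{\fq_n}(E)-2)^\ell\,\LL_\lambda(\pi)^\ell\longrightarrow0.
\]
By Lemma \ref{lemm:tame}(3), $\LL_\lambda(\pi)=0$.

Finally, let $x\in\Lambda_\phi$. By the first claim, every $\lambda$ kills $x^{\ord(q)}q^{-\ord(x)}$, so this element is a root of unity in $F_\p$. Also $\ord(\Lambda_\phi)\ne0$, because $c_{\ord}$ is injective on $A^r(\St)_E$. So $\Lambda_\phi$ and $q^\Z$ are commensurable.
\end{proof}

\end{document}
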